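\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\low}[1]{[#1]_3}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Precessing neckpinches]
{Precessing neckpinches and nonunique tangent flows\\ for anisotropic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

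\begin{abstract}
We study closed surfaces in $\RR^3$ moving by anisotropic mean curvature, for any smooth even anisotropy close to the isotropic one. We prove that an open set of initial data leads to an isolated Type-I neckpinch, and we find its asymptotics. On the time scale $\log\log\frac1{T-t}$, the axis of the neck follows the flow of an explicit vector field on the sphere. This field can have an attracting periodic orbit. As a result, there are real-analytic surface energies, arbitrarily close to area, whose gradient flows form neckpinches with a whole circle of distinct tangent flows. The failure of uniqueness is stable under perturbation of both the initial surface and the energy.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the direction in which a neck pinches off. We consider closed surfaces in $\RR^3$ that move by anisotropic mean curvature,
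\begin{equation}\label{AMCF}
\partial_tX=-m(\nu)\,H_\vp\,\nu,\qquad H_\vp=\operatorname{div}\nabla\vp(\nu).
\end{equation}
Here $\nu$ is the unit normal. The surface tension $\vp$ and the mobility $m$ are smooth positive even functions on $\Sp^2$, extended to be homogeneous of degree one, and $\vp$ is uniformly convex. This is the classical law of motion for an interface in a crystalline material \cite{ATW,TCH}. If $m=1$ on $\Sp^2$, it is the $L^2$ gradient flow of the energy $\int\vp(\nu)$. If also $\vp=1$, it is mean curvature flow (\textsc{mcf}).

Neckpinches of \textsc{mcf} were exhibited by Huisken \cite{Hu}. Their profiles were described under rotational symmetry by Angenent--Vel\'azquez \cite{AV} and Gang--Sigal \cite{GS}. Our starting point is the work of Gang, Knopf, and Sigal \cite{GKS}, who replaced rotational symmetry by discrete symmetries that hold the axis in place. They left open whether the limiting cylinder is unique when the axis is free to move, a conjecture they learned from Ecker. They also proposed that their profile is universal.

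Both expectations have since been confirmed. Gang--Knopf \cite{GK} removed the symmetries, and Colding--Minicozzi \cite{CM} proved that every cylindrical tangent flow is unique. Uniqueness also holds for compact and asymptotically conical tangent flows \cite{Sch,CS}, and a recent preprint \cite{OA} obtains it at the first singular time of every closed embedded surface in $\RR^3$. The nondegenerate neckpinch is stable \cite{SX,CDS}, and together with the round point it accounts for all singularities of a generic flow of surfaces \cite{Sz,DHS}.

One would expect this picture to survive a small anisotropy, at least a real-analytic one. Analyticity gives uniqueness of blowups in Simon's theory \cite{Si}, and the counterexamples for harmonic maps and their heat flow in \cite{Wh,To} use targets that are only smooth. We show that the profile survives but uniqueness does not. We know of no earlier example of nonunique tangent flows for \eqref{AMCF} from closed embedded initial data.

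The mechanism is simple. On a neck of radius $\rho(y)$, the normal is tilted by $\rho_y$. With anisotropy, this tilt speeds up one side of each cross-section and slows down the other, so the section drifts sideways at a rate proportional to $\rho_y/\rho$. The two halves of the neck drift in opposite directions, and the axis turns. The rate of turning is proportional to the parameter $b$ in the profile $\sqrt{1+by^2}$, and $b$ decays too slowly to be integrable. The closest phenomenon we know is the factor $|\log(T-t)|^{i\mu}$ in the blowup of the complex Ginzburg--Landau equation \cite{MZ}.

No analogue of Huisken's monotonicity formula is available for \eqref{AMCF}. Our proof is a single bootstrap machine, which runs the flow for a fixed time and then magnifies it. Such iterations go back to the renormalization method of Bricmont--Kupiainen \cite{BK}, and we choose the scale, center, and axis adaptively, as in \cite{GS,GKS,GK}. We describe the neck by the support functions of its cross-sections and estimate their derivatives in a slow axial variable. In these terms, only the maximum principle and Schauder estimates are needed.
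\smallskip

The following objects are defined in Section~\ref{Basic}. The number $\eta$ measures the anisotropy, and it is small if $m$ and $\vp$ are close to $1$ in $C^{12}(\Sp^2)$. For each $e\in\Sp^2$, there is a self-similarly shrinking cylinder $\sqrt{-2t}\,\cC_e$ with axis $e$, whose cross-section has support function $g_e$. Finally, $Y$ is the smooth vector field on $\Sp^2$ given by \eqref{DefY}.

\begin{main}
There is $\eta_0>0$ such that the following holds whenever $\eta\le\eta_0$. Let $e_0\in\Sp^2$, and let $b_0>0$ be sufficiently small. Then there is a nonempty open set of smooth embedded spheres $M_0$ whose flows $M_t$ become singular at a finite time $T$ and a point $x_*$, in the following way. Set $\lambda=\sqrt{2(T-t)}$ and $\tau=-\log\lambda$. There are Lipschitz functions $e(\tau)\in\Sp^2$ and $b(\tau)\in(0,2b_0)$, with $e=e_0$ at $t=0$, such that:
\begin{itemize}
\item[(i)] The flow is smooth on $[0,T)$, its second fundamental form satisfies $|A|=\cO(\lambda^{-1})$, and $x_*$ is its only singular point at time $T$.
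\item[(ii)] Near the origin, the cross-section of $\lambda^{-1}(M_t-x_*)$ at height $y$ along the axis $e$ is a convex curve with support function
\[
\sqrt{1+by^2}\;g_e(\theta)+\cO(b^{1/2})\qquad(|y|\le b^{-1/2}).
\]
No other part of the surface comes within distance $b^{-1/2}$ of the origin.
\item[(iii)] For an absolute constant $C$, the parameters satisfy
\[
\Big|\frac{d}{d\tau}\frac1b-2\Big|\le C\eta+\cO(b^{1/4})\le1
\qquad\text{and}\qquad
\frac{de}{d\tau}=b\,Y(e)+\cO(b^{5/4}).
\]
\item[(iv)] Let $\Omega$ be the set of limit points of $e(\tau)$ as $\tau\to\infty$. The tangent flows at $(x_*,T)$ are exactly the flows $\sqrt{-2t}\,\cC_e$ with $e\in\Omega$. They have multiplicity one, and convergence to them is smooth. The blowups of the final surface $M_T$ at $x_*$ are exactly the lines $\RR e$ with $e\in\Omega$.
\end{itemize}
\end{main}

By (iii), the integral $\int b\dd\tau$ grows like $\log\log\frac1{T-t}$, while $\int b^{5/4}\dd\tau$ is finite. So the axis follows $Y$ for an infinite time, with an integrable error. Our principal consequence is the following.

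\begin{corollary}[Nonuniqueness]\label{Precess}
Let $m=1$. There are even polynomials $\vp$ on $\Sp^2$, arbitrarily close to $1$ in $C^\infty$, with the following property. For a nonempty open set of smooth embedded spheres, the first singularity of \eqref{AMCF} is an isolated Type-I neckpinch whose tangent flows are the shrinking cylinders $\cC_e$ for \emph{all} $e$ on the equator. The axis turns through an angle comparable to $\log\log\frac1{T-t}$.

For every pair $(m,\vp)$ sufficiently close to one of these in $C^{12}$, there is still an open set of initial data for which the axis turns forever and the tangent flow is not unique.
\end{corollary}

The same law identifies two cases in which the axis does settle down. The first is the flow associated with a Finsler metric \cite{BP}.

\begin{corollary}[Convergence]\label{Settle}
Consider the solutions in the Main Theorem.
\begin{itemize}
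\item[(a)] If $m=\vp$, then $Y\equiv0$ and the tangent flow is unique.
\item[(b)] If $\vp=1$, and the function $\mathcal R(e)=\int_{\Sp^2\cap e^\perp}m$ has finitely many critical points, then the axis converges to one of them.
\end{itemize}
\end{corollary}

These results concern small anisotropies and an open set of initial data. We make no claim to classify all singularities of \eqref{AMCF}.

\section{Basic evolution equations}\label{Basic}

We work with a slightly more general equation. Let $\nu\mapsto a_\nu$ be a smooth even map from $\Sp^2$ to symmetric bilinear forms on $\RR^3$, with $a_\nu(\nu,\cdot)=0$ and $a_\nu$ positive definite on $\nu^\perp$. Write $a_p=a_{p/|p|}$ for $p\ne0$. We study
\begin{equation}\label{Flow}
\partial_tX=-\tr(a_\nu A)\,\nu,\qquad
\eta:=\|a_\nu-(I-\nu\otimes\nu)\|_{C^{10}(\Sp^2)}.
\end{equation}
Equation~\eqref{AMCF} is the case $a_p=m(p)\nabla^2\vp(p)$. We always assume that $\eta$ is small.

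We write $C^{j+1/2}$ for the H\"older space $C^{j,1/2}$, and also for its parabolic version. The following facts are standard \cite{Li}. A closed embedded surface has a smooth embedded evolution for a short time. While $|A|$ is bounded, the flow is locally a graph, on regions of definite size, that solves a uniformly parabolic equation $u_t=a^{ij}(\nabla u)u_{ij}$. Schauder estimates then bound all derivatives at positive times, so the flow can be continued. They also bound the $C^{5/2}$ norm up to $t=0$ wherever the initial surface is bounded in $C^{5/2}$.

\subsection{Tubes}
Fix an orthonormal frame with third vector $e$. Write points as $x+ye$ with $x\in e^\perp$. Let $n(\theta)\in e^\perp$ be the unit vector at angle $\theta$, and let $n'$ be its derivative. A function $h(\theta,y)$ with $r:=h+h_{\theta\theta}>0$ defines the \emph{tube}
\[
X=hn+h_\theta n'+ye,
\]
whose cross-section at height $y$ has support function $h(\cdot,y)$. The vector $p=n-h_ye$ is normal to it. As shown in Appendix~\ref{Tubes}, equation~\eqref{Flow} for a tube is
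\begin{equation}\label{TubeEq}
h_t=\cF[h]:=a_p(e,e)\,h_{yy}-\frac{\Phi(\theta,h_y,h_{\theta y})}{r},
\end{equation}
where $\Phi(\theta,s,q):=a_{n-se}(n'-qe,\,n'-qe)$. We expand
\[
\Phi=\alpha-\chi s-2\beta q+\Phi_2(\theta,s,q)+\cO(|s|^3+|q|^3),
\]
where $\Phi_2$ is a quadratic form in $(s,q)$ and
\[
\alpha=a_n(n',n'),\qquad \beta=a_n(n',e),\qquad
\chi=\partial_s\big|_{s=0}\,a_{n+se}(n',n').
\]
Since $a$ is even, $\alpha$ is $\pi$-periodic, while $\beta$ and $\chi$ change sign under $\theta\mapsto\theta+\pi$. For \textsc{mcf}, one has $\alpha=1$, $\beta=\chi=0$, and $\Phi_2=q^2$. In general, the coefficients differ from these values by at most $C\eta$ in $C^8$.

\subsection{Cylinders and the drift field}
The function $h=\sqrt{-2t}\,g(\theta)$ solves \eqref{TubeEq} precisely when
\begin{equation}\label{Shrinker}
g\varrho=\alpha,\qquad \varrho:=g+g''.
\end{equation}
This equation was studied for general even $\alpha$ by Gage--Li \cite{GL}. We need only the perturbative case.

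\begin{lemma}\label{Spectrum}
Equation~\eqref{Shrinker} has a unique solution $g=g_e$ near $1$. It is smooth and $\pi$-periodic, depends smoothly on the frame, and satisfies $\|g-1\|_{C^{10}}\le C\eta$. The operator
\[
\cL u:=\frac g\varrho\,(u''+u)
\]
is self-adjoint on $L^2(\frac\varrho g\dd\theta)$. It has the simple eigenvalue $1$, with eigenfunction $g$. Its kernel is $\{\xi\cdot n:\xi\in e^\perp\}$, and the rest of its spectrum lies in $(-\infty,-2]$.
\end{lemma}

\begin{proof}
The linearization of \eqref{Shrinker} at $g=1$ is $u\mapsto u''+2u$, which is invertible on $\Sp^1$. The implicit function theorem gives $g$, and uniqueness gives periodicity. The stated eigenfunctions are checked directly. The remaining eigenvalues are at most $-3$ when $g=1$, so the min-max principle gives the last claim.
\end{proof}

We take $\eta$ small enough that $\varrho\ge\frac23$. Put $\bar\alpha=\int\alpha\dd\theta$ and $G=\int n\otimes n\,\frac\varrho g\dd\theta$. The spectral decomposition of a function $u$ on $\Sp^1$ is
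\[
u=(\ell u)\,g+(Pu)\cdot n+u^\perp,\qquad
\ell u=\frac1{\bar\alpha}\int u\varrho\dd\theta,\qquad
Pu=G^{-1}\!\int u\,n\,\frac\varrho g\dd\theta.
\]
We define $f:=(\chi g+2\beta g')/\varrho$ and
\begin{equation}\label{DefY}
Y(e):=Pf=G^{-1}\int_0^{2\pi}\Big(\chi+2\beta\,\frac{g'}{g}\Big)n\dd\theta\ \in e^\perp.
\end{equation}
This does not depend on the frame in $e^\perp$, and $|Y|+\|f\|_{C^8}\le C\eta$. We also use the normalized cross-sectional area
\[
S:=\frac1{\bar\alpha}\int h\,r\dd\theta.
\]
It is unchanged by translating a cross-section. If $h=\rho g+v$ with $\rho$ independent of $\theta$, then
\begin{equation}\label{SExpand}
S=\rho^2+2\rho\,\ell v+\frac1{\bar\alpha}\int v(v+v_{\theta\theta})\dd\theta.
\end{equation}

\subsection{Norms and assumptions}
Let $\Box:=\partial_t-a_\nu^{ij}\nabla_i\nabla_j$. Appendix~\ref{Tubes} gives an absolute constant $C_1$ with
\begin{equation}\label{AEq}
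\Box|A|^2\le C_1|A|^4.
\end{equation}
Fix $\delta\le\frac12$ with $C_1\delta^2\le\frac18$, and set $K=4/\delta\geq 8$. An integer $k\ge5$ will be fixed in Section~\ref{Slow}.

Given $\ve>0$, we introduce the slow variable and slow derivative
\[
Z=\ve y,\qquad D=\partial_Z=\ve^{-1}\partial_y,
\]
along with the regions
\[
\Sigma_R=\Sp^1\times[-R/\ve,R/\ve],\qquad
Q_R=\{x+ye:\ |x|\le R/\ve,\ |y|\le R/\ve\}.
\]
H\"older norms on $\Sigma_R$ always refer to the variables $(\theta,y)$. We set
\[
\|v\|_j:=\max_{i\le j}\|D^iv\|_{C^{5/2}(\Sigma_R)},\qquad
\low v:=\max_{i\le3}\sup_{|Z|\le R}\|D^iv(\cdot,Z)\|_{C^{5/2}(\Sp^1)},
\]
with $R=K$ unless another domain is indicated.

\medskip
\textbf{Main Assumptions.} A smooth closed embedded surface $M$ satisfies these with axis $e$ and parameter $\ve$ if:
\begin{itemize}
\item[{[A1]}] $M\cap Q_K$ is a tube with support function $h=\sqrt{1+Z^2}\,g_e+v$.
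\item[{[A2]}] $\low v\le\ve$ and $\|v\|_k\le1$.
\item[{[A3]}] At $Z=0$, one has $S=1$, $DS=0$, and $D^2S=2$.
\item[{[A4]}] At $Z=0$, one has $|Pv|+|DPv|\le\ve^{3/2}$.
\item[{[A5]}] $|A|\le\delta$ on $M\setminus Q_{K/2}$.
\end{itemize}
\medskip

Since $\partial_y=\ve D$, one has $\|v\|_3\le C(\low v+\ve\|v\|_4)$. The Landau--Kolmogorov inequality, applied to the translates of $v$ as a curve in $C^{5/2}(\Sp^1\times[0,1])$, bounds $\|v\|_j$ by a multiple of $\|v\|_3^{(k-j)/(k-3)}\|v\|_k^{(j-3)/(k-3)}$ for $3\le j\le k$. So [A2] implies
\begin{equation}\label{Interp}
\|v\|_3\le C\ve,\qquad \|v\|_4=\cO(\ve^{1/2}),\qquad \|v\|_{k-1}=o(1)\quad\text{as }\ve\to0.
\end{equation}

\section{The bootstrap machine}\label{Machine}

\subsection{Input}
The input is a surface $M_0$ satisfying the Main Assumptions with axis $e$ and a small parameter $\ve$. We write $b=\ve^2$. The machine has a fixed magnification $\mu\in(0,\frac14]$, and we set
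\[
L=\log\frac1\mu,\qquad t_*=\frac{1-\mu^2}2,\qquad \rho(Z,t)=\sqrt{1-2t+Z^2}.
\]
If the cross-sections did not interact, the model neck would evolve as $\rho g$. Since $\mu^{-1}\rho(\mu Z,t_*)=\rho(Z,0)$, it would reproduce itself at time $t_*$.

The constants are chosen in the order $\mu$, $k$, $\eta_0$, $\ve$. The choice of $\mu$, made in Lemma~\ref{Contract}, depends only on $K$. From now on, $C$ and $C_0$ depend only on $\mu$. The terms $\cO(\cdot)$ and $o(1)$ may also depend on $k$ and $a$, but they are uniform in the surface and the frame.

\subsection{Output}

\begin{theorem}\label{Step}
Let $\eta\le\eta_0$, and let $\ve$ be sufficiently small. Then the flow from $M_0$ is smooth on $[0,t_*]$. On this interval, $|A|\le2/\mu$ everywhere, $|A|\le2\delta$ outside $Q_{K/2+1}$, and $M_t\cap Q_{K/2}$ is a tube with $h=\rho g+\cO(\ve)$.

Moreover, there are $\tilde x=\cO(\ve)$, $\tilde\mu=\mu+\cO(\ve^2)$, $\tilde e$, and $\tilde b=\tilde\ve^2$ such that $\tilde\mu^{-1}(M_{t_*}-\tilde x)$ satisfies the Main Assumptions with axis $\tilde e$ and parameter $\tilde\ve$. They satisfy
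\begin{equation}\label{Recursion}
\Big|\frac1{\tilde b}-\frac1b-2L\Big|\le C\eta+\cO(b^{1/4}),\qquad
\tilde e=e+Lb\,Y(e)+\cO(b^{5/4}).
\end{equation}
\end{theorem}

\subsection{Structure}
Section~\ref{Rough} gives rough control of the whole surface up to time $t_*$. Section~\ref{Slow} shows that the neck remains slowly varying, and expands it to first order in $\ve$. The drift of the axis appears at this order, while the change in $b$ appears at the next. Both are computed in Section~\ref{Params}. Section~\ref{Fluct} shows that magnification contracts what remains, and completes the proof of Theorem~\ref{Step}.

\section{Rough estimates in the inner and outer regions}\label{Rough}

\begin{lemma}\label{RoughLemma}
For small $\ve$, the flow is smooth on $[0,t_*]$, and:
\begin{itemize}
\item[(a)] $|A|\le2/\mu$ everywhere, and $|A|\le2\delta$ outside $Q_{K/2+1}$.
\item[(b)] $M_t\cap Q_{K-1}$ is a tube. The function $v:=h-\rho g$ is bounded by $C$ in $C^{5/2}(\Sigma_{K-1}\times[0,t_*])$, and $\sup_t\|v\|_{C^2(\Sigma_{K-1})}=o(1)$.
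\end{itemize}
\end{lemma}

\begin{proof}
Initially $|A|\le2$. Set $\Gamma=4/\mu$, and let $[0,t']\subset[0,t_*]$ be an interval on which the flow is smooth and $|A|\le\Gamma$. It suffices to prove (a) and (b) on $[0,t']$, uniformly in $t'$, because (a) improves the bound $\Gamma$.

\emph{The outer region.} Let $x_1\notin Q_{K/2+1}$, and define
\[
u=|A|^2,\qquad w=\ve^2\Gamma^2e^{2C_1\Gamma^2t}\big(|X-x_1|^2+8t\big).
\]
By [A5], one has $u-w\le\delta^2$ at $t=0$. By \eqref{Ambient}, one has $\Box w\ge2C_1\Gamma^2w$. So wherever $u\ge w$, inequality~\eqref{AEq} gives
\[
\Box(u-w)\le C_1u^2-2C_1\Gamma^2w\le C_1(u-w)^2.
\]
The maximum principle yields $u-w\le\delta^2/(1-C_1\delta^2t)\le2\delta^2$. If $x_1\in M_t$, then $w=\cO(\ve^2)$ at that point, and hence $|A|\le2\delta$ there.

\emph{The inner region.} Points move with speed at most $C\Gamma$. So every point of $M_t\cap Q_{K-1}$ started on the tube inside $Q_{K-1/2}$, and this part of the flow is bounded in $C^{5/2}$ up to $t=0$.

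Take any sequence of such flows with $\ve\to0$. Recenter each one at a height $Z/\ve$ with $|Z|\le K-\frac12$. After passing to a subsequence, the frames and the numbers $Z$ and $t'$ converge. The flows then converge locally in $C^2$ to a complete immersed flow with bounded curvature. By \eqref{Interp}, its initial surface is the cylinder with support function $\rho(Z,0)g$.

For a definite time, the limit is a normal graph over the shrinking cylinder $\rho(Z,t)g$. The graph function is bounded, vanishes initially, and solves a linear uniformly parabolic equation with bounded coefficients. It therefore vanishes. Repeating this finitely many times identifies the limit with the shrinking cylinder.

Thus the flow in $Q_{K-1}$ is everywhere locally $C^2$-close to the model. In particular, its cross-sections are uniformly convex curves, and (b) follows. Since $\rho\varrho\ge\frac23\mu$, we get $|A|\le2/\mu$ in $Q_{K-1}\supset Q_{K/2+1}$. This completes the proof of (a).
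\end{proof}

\section{Estimates of slow derivatives}\label{Slow}

Let $J(u)$ denote the $2$-jet of $u$ in $(\theta,y)$, and regard $\cF$ as a function of $\theta$ and the jet. The jet $J(\rho g)$ is a smooth function of $(\theta,Z,t,\ve)$. By \eqref{TubeEq} and \eqref{Shrinker},
\[
\cF[\rho g]-\partial_t(\rho g)=\ve\rho^{-2}Zf+\ve^2E,
\]
where $E(\theta,Z,t,\ve)$ is smooth up to $\ve=0$. Hence
\begin{equation}\label{vEq}
v_t=\cG\big(\theta,Z,t,J(v)\big)+\ve\rho^{-2}Zf+\ve^2E.
\end{equation}
Here $\cG(\cdot,J):=\cF(J(\rho g)+J)-\cF(J(\rho g))$. It is smooth, uniformly in $\ve$, and it vanishes at $J=0$.

Set $R_j=K-1-\frac{j+1}{k+1}$ and
\[
N_j:=\max_{i\le j}\|D^iv\|_{C^{5/2}(\Sigma_{R_j}\times[0,t_*])},\qquad N_{-1}:=0.
\]

\begin{proposition}\label{SlowProp}
There is a constant $C_0$, independent of $k$, such that
\[
N_3\le C\ve,\qquad N_4=\cO(\ve^{1/2}),\qquad N_{k-1}=o(1),\qquad N_k\le C_0+o(1).
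\]
Moreover, $\|D^jv(t_*)\|_{C^l(\Sigma_{K/2})}=\cO(1)$ for each $l$ and all $j\le k$.
\end{proposition}

\begin{proof}
For $j\ge1$, apply $D^j$ to \eqref{vEq}. The term of highest order is $\partial_J\cG\cdot J(D^jv)$. Every other term coming from $\cG$ either contains a factor $J(D^iv)$ with $1\le i<j$, or is $(\partial_Z^j\cG)(\cdot,J(v))$, which vanishes with $J(v)$. So as long as $N_{j-1}\le1$,
\[
\|\cP D^jv\|_{C^{1/2}(\Sigma_{R_{j-1}}\times[0,t_*])}\le C_j(\ve+N_{j-1}),
\qquad \cP:=\partial_t-\partial_J\cG\cdot J.
\]
The same holds for $j=0$ if $\partial_J\cG$ is averaged over the segment from $0$ to $J(v)$. The constants $C_j$ with $j\le3$ depend only on $\mu$.

By Lemma~\ref{RoughLemma}, these operators are uniformly parabolic, and their coefficients are bounded in $C^{1/2}$ in terms of $\mu$ alone. We also have the crude bounds $|v|\le1$ and $|D^jv|\le\ve^{-1}N_{j-1}$. So Lemma~\ref{Local} gives, after enlarging $C_j$,
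\[
\|D^jv\|_{C^{5/2}(\Sigma_{R_j}\times[0,t_*])}\le C_0\|D^jv(0)\|_{C^{5/2}}+C_j(\ve+N_{j-1}).
\]
The four estimates follow by induction on $j$ from \eqref{Interp} and [A2].

At positive times, all $(\theta,y)$-derivatives of $h$ are bounded. Interior Schauder estimates of higher order, applied to the same equations in the same order, give the last claim.
\end{proof}

We now fix $k\ge5$ so that
\begin{equation}\label{ChooseK}
C_0\,\mu^{k-1}\le\tfrac14.
\end{equation}

\begin{proposition}\label{Expansion}
Let $s(Z)=\log\big(\rho(Z,0)/\rho(Z,t_*)\big)$, so that $s(0)=L$. Then
\[
v(t_*)=e^{s\cL}v(0)+\ve Z\int_0^se^{\sigma\cL}f\dd\sigma+\cO(\ve^{3/2})
\]
in the norm $\low\cdot$ on $|Z|\le K/2$.
\end{proposition}

\begin{proof}
At the model, the derivative of $\cF$ with respect to $r$ is $\rho^{-2}g/\varrho+\cO(\ve)$. Its other arguments are $h_y$, $h_{\theta y}$, and $h_{yy}$, and the corresponding derivatives of $v$ are $\ve$ times derivatives of $Dv$ of order at most one. So \eqref{vEq} can be written as
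\[
v_t=\rho^{-2}\big(\cL v+\ve Zf\big)+W,
\]
where
\[
\max_{i\le3}\|D^iW\|_{C^{1/2}}=\cO\big(\ve N_4+N_3^2+\ve^2\big)=\cO(\ve^{3/2}).
\]
For each fixed $Z$, this is a uniformly parabolic equation on $\Sp^1$. Apply Schauder estimates to it and to its first three $Z$-derivatives. They show that dropping $W$ changes the solution by $\cO(\ve^{3/2})$ in $\low\cdot$. The remaining equation is solved by the stated formula, since $\int_0^{t_*}\rho^{-2}\dd t=s$.
\end{proof}

\section{Estimates to control the parameters $e$ and $b$}\label{Params}

The displacement and the slope of the center line at time $t_*$ are
\[
\xi:=Pv\big|_{Z=0,\,t=t_*},\qquad \zeta:=\ve\,DPv\big|_{Z=0,\,t=t_*}.
\]

\begin{lemma}\label{Axis}
One has $\xi=\cO(\ve^{3/2})$ and $\zeta=L\ve^2Y(e)+\cO(\ve^{5/2})$.
\end{lemma}

\begin{proof}
Since $Pe^{\sigma\cL}=P$ and $Pf=Y$, Proposition~\ref{Expansion} gives
\[
Pv(t_*)=Pv(0)+\ve Zs(Z)\,Y+\cO(\ve^{3/2})
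\]
in $C^3$ with respect to $Z$. Now use [A4].
\end{proof}

\begin{lemma}\label{Area}
At $t=t_*$ and $Z=0$, one has $S=\mu^2+\cO(\ve^2)$, $DS=\cO(\ve^2)$, and
\[
|D^2S-2+4L\ve^2|\le C\eta\ve^2+\cO(\ve^{5/2}).
\]
Moreover, $S(Z,t_*)-\mu^2-Z^2=\cO(\ve)$ in $C^3([-K/2,K/2])$.
\end{lemma}

\begin{proof}
The last claim follows from \eqref{SExpand} and $N_3\le C\ve$. In the rest of the proof, errors are measured in $C^2$ with respect to $Z$. Since $S_t=\frac2{\bar\alpha}\int h_t\,r\dd\theta$, equation~\eqref{TubeEq} gives
\begin{align*}
S_t=-2&+\frac{2\ve}{\bar\alpha}\int(\chi\,Dh+2\beta\,Dh_\theta)\dd\theta\\
&+\frac{2\ve^2}{\bar\alpha}\int\big\{a_n(e,e)\,r\,D^2h-\Phi_2(\theta,Dh,Dh_\theta)\big\}\dd\theta+\cO(\ve^3).
\end{align*}
Substitute $h=\rho g+v$.

In the first integral, the contribution of $\rho g$ vanishes, because $\chi g+2\beta g'$ changes sign under $\theta\mapsto\theta+\pi$. The contribution of $v$ to $S_t$ is at most $C\eta\ve N_3\le C\eta\ve^2$.

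In the second integral, the contribution of $v$ to $S_t$ is $\cO(\ve^2N_4)=\cO(\ve^{5/2})$. Replacing $g$, $\bar\alpha$, $a$, and $\Phi_2$ by their isotropic values then costs at most $C\eta\ve^2$. What remains is $2\ve^2\rho D^2\rho$. Therefore
\[
\Big\|S_t+2-\frac{2\ve^2(1-2t)}{1-2t+Z^2}\Big\|_{C^2}\le C\eta\ve^2+\cO(\ve^{5/2}).
\]
At $Z=0$, the second derivative of the fraction is $-4\ve^2/(1-2t)$. Integrate in time, using [A3] and $\int_0^{t_*}(1-2t)^{-1}\dd t=L$.
\end{proof}

\section{Estimates to control the fluctuation}\label{Fluct}

Define
\[
u:=v(t_*)-(\xi+y\zeta)\cdot n.
\]
By construction, $Pu$ and $DPu$ vanish at $Z=0$.

\begin{lemma}\label{Contract}
If $\mu$ is small enough, depending only on $K$, then on $|Z|\le K$,
\[
\low{\mu^{-1}u(\theta,\mu Z)}\le\tfrac14\ve+C\eta\ve+\cO(\ve^{3/2}).
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{Expansion}, Lemma~\ref{Axis}, and the bounds on $f$ and $Y$, the function $u$ differs from $e^{s\cL}v(0)$ by at most $C\eta\ve+\cO(\ve^{3/2})$ in $\low\cdot$. So it suffices to estimate
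\[
\mu^{-1}\Big\{q\,(\ell v)(\mu Z)\,g+(Pv)(\mu Z)\cdot n+e^{(\log q)\cL}v^\perp(\cdot,\mu Z)\Big\},
\]
where $v=v(0)$ and
\[
q(Z):=e^{s(\mu Z)}=\frac{\sqrt{1+\mu^2Z^2}}{\mu\sqrt{1+Z^2}}.
\]
In this proof, $C_K$ denotes constants that do not depend on $\mu$. The functions $\mu q$ and $(\mu q)^{-1}$ are bounded by $C_K$ in $C^3([-K,K])$. We take $\mu$ small enough that $\log q\ge1$.

By [A3] and \eqref{SExpand}, the $2$-jet of $\ell v$ at $Z=0$ is $\cO(\ve^2)$. By [A2] and Taylor's theorem, the first term contributes at most $C_K\mu^{-2}\mu^3\ve+\cO(\ve^2)$.

By [A4], the $1$-jet of $Pv$ at $Z=0$ is $\cO(\ve^{3/2})$. So the second term contributes at most $C_K\mu^{-1}\mu^2\ve+\cO(\ve^{3/2})$.

For $\sigma\ge1$ and $i\le3$, Lemma~\ref{Spectrum} and elliptic regularity give
\[
\|\cL^ie^{\sigma\cL}w^\perp\|_{C^{5/2}(\Sp^1)}\le C_Ke^{-2\sigma}\|w\|_{L^2}.
\]
So the third term contributes at most $C_K\mu^{-1}\mu^2\ve$.

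The total is $C_K\mu\ve+\cO(\ve^{3/2})$. We fix $\mu$ with $C_K\mu\le\frac14$.
\end{proof}

Next we straighten the axis. Translate $M_{t_*}$ by $-\xi$, and then apply the time-one rotation generated by the Killing field
\[
V(x+ye)=-y\zeta+(\zeta\cdot x)e.
\]
This rotation takes a unit vector $\tilde e=e+\zeta+\cO(|\zeta|^2)$ to $e$. It changes the planes in which cross-sections are taken, but the effect is small.

\begin{lemma}\label{Rotate}
On $\Sigma_{K/3}$, the resulting surface is a tube with support function
\[
\hat h=\rho(Z,t_*)\,g+u+\hat E,\qquad \|\hat E\|_k=\cO(\ve^2),\qquad\|\hat E\|_3=\cO(\ve^3).
\]
\end{lemma}

\begin{proof}
The rotations through times $\sigma\in[0,1]$ move the points of $Q_{K/2}$ by $\cO(\ve)$. So the rotated surfaces are tubes on $\Sigma_{K/3}$, and their support functions $h^\sigma$ are bounded in every $C^l$. By \eqref{Velocity}, they satisfy $\partial_\sigma h^\sigma=V\cdot p$.

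Write $\zeta=\ve^2\bar\zeta$ and $w=h^\sigma+\sigma y\,\zeta\cdot n$. Then $\bar\zeta=\cO(1)$, and
\[
\partial_\sigma w=-\ve^2\big(w_y-\ve^2\sigma\,\bar\zeta\cdot n\big)
\big(\bar\zeta\cdot(wn+w_\theta n')-\ve\sigma Z|\bar\zeta|^2\big).
\]
By induction, for $i\ge1$, the derivative $\partial_\sigma^iw$ is $\ve^{i+1}$ times a polynomial in $\ve,\sigma,Z,\bar\zeta,n,n'$, and the $(\theta,y)$-derivatives of $w$.

We have $\hat E=w|_{\sigma=1}-w|_{\sigma=0}$. Expand it by Taylor's formula at $\sigma=0$, and use the last claim of Proposition~\ref{SlowProp}. The term with $i=1$ is $\cO(\ve^2)$ in $\|\cdot\|_k$. It is $\cO(\ve^3)$ in $\|\cdot\|_3$, because it contains the factor $w_y=\ve Dw$. The terms with $2\le i\le k+1$ are $\cO(\ve^3)$ in $\|\cdot\|_k$. The remainder is $\cO(\ve^{k+3})$ in $C^{k+3}(\Sigma_{K/3})$, and hence $\cO(\ve^3)$ in $\|\cdot\|_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Step}]
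The first paragraph of the theorem follows from Lemma~\ref{RoughLemma} and Proposition~\ref{SlowProp}. The formula for $\tilde e$ follows from Lemma~\ref{Axis}.

\emph{Normalization.} We regard $\hat h$ as the support function of the unrotated surface in the rotated frame, whose axis is $\tilde e$. In this frame, $g$ and $P$ are replaced by $\tilde g=g+\cO(\ve^2)$ and $\tilde P=P+\cO(\ve^2)$. The number $\bar\alpha$ changes by at most $C\eta|\zeta|\le C\eta\ve^2$. Together with Lemma~\ref{Rotate}, this shows that the new normalized area $\hat S$ satisfies all the conclusions of Lemma~\ref{Area} on $|Z|\le K/3$.

So $\hat S$ has a nondegenerate minimum at a point $Z_0=\cO(\ve^2)$. Define
\[
\tilde\mu^2=\hat S(Z_0),\qquad \tilde\ve^2=\tfrac12\ve^2D^2\hat S(Z_0),\qquad \tilde x=\xi+\ve^{-1}Z_0\,\tilde e.
\]
With these choices, $\tilde\mu^{-1}(M_{t_*}-\tilde x)$ satisfies [A3]. Since $D^3\hat S=\cO(\ve)$, we have
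\[
|\tilde b-b+2Lb^2|\le C\eta b^2+\cO(b^{9/4}),
\]
which gives \eqref{Recursion}. The old and new slow variables are related by
\[
Z=Z_0+\mu'\tilde Z,\qquad \mu'=\ve\tilde\mu/\tilde\ve=\mu+\cO(\ve^2).
\]
Because $\mu\le\frac14$, the new region $Q_K$ corresponds to a subset of the old region $Q_{K/3}$. So [A1] holds.

\emph{The fluctuation.} By Lemma~\ref{Rotate}, the new fluctuation is
\[
\tilde v(\theta,\tilde Z)=\tilde\mu^{-1}u(\theta,Z_0+\mu'\tilde Z)+\cO(\ve^2)
\]
in the new norm $\|\cdot\|_k$. The change of variables multiplies $D$ by $\mu'$ and $\partial_y$ by $\tilde\mu<1$. So Proposition~\ref{SlowProp} and \eqref{ChooseK} give
\[
\|\tilde v\|_k\le C_0\mu^{k-1}+o(1)\le1.
\]
Since $N_4$ is bounded, we also have $\tilde v=\mu^{-1}u(\theta,\mu\tilde Z)+\cO(\ve^2)$ in $\low\cdot$. Take $\eta_0$ small enough that $C\eta\le\frac14$ in Lemma~\ref{Contract}. Then
\[
\low{\tilde v}\le\tfrac12\ve+\cO(\ve^{3/2})\le\tilde\ve,
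\]
which proves [A2]. The $1$-jet of $Pu$ vanishes at $0$, so the $1$-jet of $\tilde P\tilde v$ there is $\cO(\ve^2)$. This proves [A4].

\emph{The outer region.} Outside the old region $Q_{K-1}$, the rescaled curvature is at most $2\delta\tilde\mu\le\delta$. On the part of the old tube that lies outside the new region $Q_{K/2}$, one has $|Z|\ge\mu K/2-o(1)$. By Lemma~\ref{RoughLemma}(b), the rescaled curvature there is at most
\[
\frac{\mu}{\rho(Z,t_*)\varrho}+o(1)\le\frac3K+o(1)\le\delta.
\]
This proves [A5].
\end{proof}

\section{Proof of the Main Theorem}\label{MainProof}

\begin{proof}[Proof of Main Theorem]
\emph{Initial data.} Let $\ve^2=b_0$. Take the tube $h=\sqrt{1+Z^2}\,g_{e_0}$ on $|Z|\le K+1$. Where $|Z|\ge K/2$, its curvature is at most $3/K+o(1)<\delta$. Continue both ends by slowly increasing the radius and making the cross-sections round, and then close them with large caps. This gives a smooth embedded sphere satisfying the Main Assumptions, with strict inequalities.

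For any sufficiently close surface, $S$ still has a nondegenerate minimum. We can restore [A3] by a small axial translation, a dilation, and a small change of $\ve$. The other assumptions persist. This gives the open set of initial data.

\emph{Iteration.} Take $\eta_0$ and $b_0$ small enough that the error in the first part of \eqref{Recursion} is at most $L/2$. Then $\tilde b<b$, so Theorem~\ref{Step} can be applied indefinitely. It produces times $t_j$, scales $\lambda_j$, centers $x_j$, axes $e_j$, and parameters $b_j\searrow0$. They satisfy \eqref{Recursion} and
\[
t_{j+1}-t_j=t_*\lambda_j^2,\qquad
\lambda_{j+1}=\lambda_j\big(\mu+\cO(b_j)\big),\qquad
x_{j+1}-x_j=\cO(\lambda_jb_j^{1/2}).
\]
Summing geometric series shows that $t_j\to T<\infty$ and $x_j\to x_*$, with
\[
2(T-t_j)=\lambda_j^2\big(1+\cO(b_j)\big),\qquad x_j-x_*=\cO(\lambda_jb_j^{1/2}).
\]
Thus $\tau$ increases by $L+\cO(b_j)$ on $[t_j,t_{j+1}]$. On this interval, interpolate $1/b$ linearly in $\tau$, and interpolate $e$ along a geodesic at constant speed. Then \eqref{Recursion} gives (iii).

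On the same interval, Theorem~\ref{Step} gives $|A|=\cO(\lambda^{-1})$. It also gives the profile in (ii), but with center $x_j$ and axis $e_j$. Passing to $x_*$ and $e(\tau)$ moves the rescaled region by $\cO(b^{1/2})$. By \eqref{Velocity}, this changes the support function by $\cO(b^{1/2})$. So (ii) holds.

\emph{Isolation.} We use an argument of the type introduced by Giga--Kohn \cite{GiK}. Let $B$ be a closed ball not containing $x_*$. The $j$th neck region has size $\cO(\lambda_jb_j^{-1/2})$, which tends to zero. So for $t$ near $T$, Theorem~\ref{Step} shows that $u=|A|^2$ satisfies
\[
C_1u\le\frac{4C_1\delta^2}{T-t}\le\frac1{2(T-t)}\qquad\text{in }B.
\]
Let $\psi$ be a cutoff function supported in $B$, and let $W=1+\max\psi^4u$. At a positive maximum of $\psi^4u$, inequality~\eqref{AEq} and identity~\eqref{Ambient} give
\[
\Box(\psi^4u)\le C_1\psi^4u^2+\cO(\psi^2u).
\]
Since $\psi^2u\le W u^{1/2}$, it follows that
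\[
W'\le\Big(C_1\sup_Bu+\cO\big((T-t)^{-1/2}\big)\Big)W.
\]
Hence $u=\cO((T-t)^{-1/2})$ on a smaller ball. That bound is integrable in time, so repeating the argument shows that $u$ is bounded on a still smaller ball. This proves (i).

\emph{Blowups.} By (iii), the axis changes by $o(1)$ on $\tau$-intervals of bounded length. So (ii) shows that the rescalings by any sequence of scales $\lambda\to0$ converge to $\sqrt{-2t}\,\cC_e$ along any subsequence for which the corresponding axes converge to $e$. The convergence is smooth by (i), and it has multiplicity one by (ii).

Finally, (i) shows that points move by $\cO(\lambda)$ between times $t$ and $T$. So in the ball of radius $\frac12\lambda b^{-1/2}$ about $x_*$, the set $M_T$ and the line $x_*+\RR e(\tau)$ lie within distance $\cO(\lambda)$ of each other. This radius tends continuously to zero, and $\tau$ changes by a bounded amount when it is halved. This proves (iv).
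\end{proof}

\section{Dynamics of the axis}\label{Examples}

We now specialize to $a=m\nabla^2\vp$. Restrict $m$ and $\vp$ to the circle $n(\theta)$, and put
\[
\psi(\theta)=\nabla\vp(n)\cdot e,\qquad m_e(\theta)=\nabla m(n)\cdot e.
\]
Since $\vp$ is homogeneous of degree one and $\nabla\vp$ of degree zero,
\begin{equation}\label{Coeffs}
\alpha=m(\vp+\vp''),\qquad \beta=m\psi',\qquad \chi=m_e(\vp+\vp'')+m\psi''.
\end{equation}
Introduce the slow time $\sigma=\int b\dd\tau$, which tends to infinity. By part (iii) of the Main Theorem,
\begin{equation}\label{SlowODE}
\frac{de}{d\sigma}=Y(e)+\mathcal E,\qquad \mathcal E=\cO(b^{1/4}),\qquad \int|\mathcal E|\dd\sigma=\cO(b_0^{1/4}).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{Settle}]
If $m=\vp$, then $g=\vp$ solves \eqref{Shrinker}, and $m_e=\psi$. By \eqref{Coeffs},
\[
\chi+2\beta g'/g=(\vp\psi)''+\vp\psi.
\]
The integral of this against $n$ is zero. So $Y\equiv0$, and \eqref{SlowODE} shows that $e$ converges.

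If $\vp=1$, then $\psi=0$ and $GY=\int m_e\,n\dd\theta$. Moving $e$ in a direction $\xi\in e^\perp$ moves $n$ in the direction $-(\xi\cdot n)e$. Hence $GY=-\nabla\mathcal R$. Since $G$ is positive definite, \eqref{SlowODE} gives $\int|\nabla\mathcal R(e)|^2\dd\sigma<\infty$. The integrand is uniformly continuous, so it tends to zero. Thus the connected set $\Omega$ consists of critical points, and it is a single point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Precess}]
For $m=1$, equations~\eqref{DefY} and \eqref{Coeffs} become
\begin{equation}\label{YGrad}
Y=G^{-1}\int\big(\psi''+2\psi'g'/g\big)n\dd\theta,\qquad g(g+g'')=\vp+\vp''.
\end{equation}
Write points of $\Sp^2$ as $\nu=(\cos\theta\cos\omega,\cos\theta\sin\omega,\sin\theta)$, and let $E_3=(0,0,1)$. We take
\[
\vp=1+\kappa f_1+\kappa^2f_2,
\]
where $\kappa>0$ is small and
\[
f_1=\Lambda\sin^2\theta+(\cos2\theta+\cos4\theta)\cos2\omega+(\cos4\theta+\cos6\theta)\sin2\omega.
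\]
The constant $\Lambda$ is chosen below. The function $f_2$ will be a linear combination of the real and imaginary parts of $(\nu_1+i\nu_2)^2$ and $(\nu_1+i\nu_2)^4$.

The two expressions in parentheses equal $2\cos\theta\cos3\theta$ and $2\cos\theta\cos5\theta$. Each is $\cos^2\theta$ times a polynomial in $\sin^2\theta$. So $\vp$ is a polynomial in $\nu$. It is even, and it is invariant under $\nu_3\mapsto-\nu_3$. By this symmetry, $Y$ is tangent to the equator. Note also that $Y$ depends smoothly on $(\kappa,e)$.

\emph{The equator attracts.} Since $G=\pi I+\cO(\kappa)$, equation~\eqref{YGrad} gives
\[
Y=-\frac\kappa\pi\int(\nabla f_1(n)\cdot e)\,n\dd\theta+\cO(\kappa^2)\qquad\text{in }C^1(\Sp^2).
\]
The term $\Lambda\nu_3^2$ of $f_1$ contributes $-2\kappa\Lambda e_3(E_3-e_3e)$, where $e_3=e\cdot E_3$. The rest of $f_1$ does not depend on $\Lambda$. Fix $\Lambda$ large. Then for any fixed $f_2$ and all small $\kappa$, the derivative of $Y\cdot E_3$ with respect to $e_3$ is negative along the equator.

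\emph{The field does not vanish on the equator.} Let
\[
e=(\sin\omega,-\cos\omega,0),\qquad e'=\partial_\omega e=(\cos\omega,\sin\omega,0).
\]
The circle in $e^\perp$ is the meridian $n=\cos\theta\,e'+\sin\theta\,E_3$. Along it, $\partial_\omega\vp=-\psi\cos\theta$. By the reflection symmetry, $G$ is diagonal in the basis $(e',E_3)$. So $Y\cdot e'$ is a positive multiple of
\begin{equation}\label{Circulation}
I(\omega)=\partial_\omega\!\int\vp\dd\theta+2\int\psi'\,\frac{g'}g\cos\theta\dd\theta.
\end{equation}
We expand $\psi=\kappa\psi_1+\cO(\kappa^2)$ and $g=1+\kappa g_1+\cO(\kappa^2)$. Then
\[
\psi_1=4\cos3\theta\sin2\omega-4\cos5\theta\cos2\omega,\qquad g_1''+2g_1=f_1''+f_1.
\]
Thus $g_1$ is obtained from $f_1$ by multiplying each $\cos j\theta$ by $c_j=(j^2-1)/(j^2-2)$. It follows that
\begin{align*}
\psi_1'\cos\theta={}&-6(\sin2\theta+\sin4\theta)\sin2\omega+10(\sin4\theta+\sin6\theta)\cos2\omega,\\
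g_1'={}&\Lambda c_2\sin2\theta-(2c_2\sin2\theta+4c_4\sin4\theta)\cos2\omega\\
&-(4c_4\sin4\theta+6c_6\sin6\theta)\sin2\omega.
\end{align*}
Multiplying and integrating, we find
\begin{align*}
\frac1\pi\int\psi_1'g_1'\cos\theta\dd\theta
={}&24c_4\sin^22\omega-40c_4\cos^22\omega-6\Lambda c_2\sin2\omega\\
&+(6c_2-8c_4-30c_6)\sin4\omega.
\end{align*}
The mean of this over $\omega$ is $-8c_4=-\frac{60}7$. The rest is a combination of $\sin2\omega$, $\sin4\omega$, and $\cos4\omega$.

The integral $\int f_1\dd\theta$ does not depend on $\omega$. On the other hand, $\partial_\omega\int f_2\dd\theta$ can be any combination of the sines and cosines of $2\omega$ and $4\omega$. We choose $f_2$ to cancel the oscillating terms of order $\kappa^2$ in \eqref{Circulation}. Then
\[
I(\omega)=-\frac{120\pi}{7}\kappa^2+\cO(\kappa^3).
\]
Fix $\kappa$ small enough that this is negative, that the equator attracts, and that $\eta<\eta_0$.

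\emph{Conclusion.} There are $w,c>0$ such that on the band $|e_3|\le w$, one has
\[
e_3\,(Y\cdot E_3)\le-ce_3^2\qquad\text{and}\qquad d\omega(Y)\le-c.
\]
Apply the Main Theorem with $e_0$ on the equator and $b_0$ small. By \eqref{SlowODE}, the axis stays in the band, and $e_3\to0$. Moreover, $-d\omega/d\sigma$ is bounded above and below by positive constants. So $\Omega$ is the whole equator, and the total angle is comparable to $\sigma$, hence to $\log\log\frac1{T-t}$.

If $(m,\vp)$ is perturbed slightly in $C^{12}$, then $Y$ changes slightly in $C^0$. It still points strictly into the band along the boundary, and $d\omega(Y)$ is still negative on the band. So for small $b_0$, the axis again stays in the band and turns forever. Then $\Omega$ meets every meridian, and the tangent flow is not unique.
\end{proof}

\appendix

\section{Anisotropic flow of tubes}\label{Tubes}

For $X=hn+h_\theta n'+ye$, one has
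\[
X_\theta=rn',\qquad X_y=h_yn+h_{\theta y}n'+e.
\]
Both are orthogonal to $p=n-h_ye$. So for any family of tubes,
\begin{equation}\label{Velocity}
\partial_th=\partial_tX\cdot p,
\end{equation}
and the right side depends only on the normal velocity. The components of $|p|A$ are
\[
p_\theta\cdot X_\theta=r,\qquad p_y\cdot X_\theta=0,\qquad p_y\cdot X_y=-h_{yy}.
\]
The basis dual to $(X_\theta,X_y)$ is represented, modulo $p$, by $r^{-1}(n'-h_{\theta y}e)$ and $e$. Therefore
\[
|p|\tr(a_\nu A)=r^{-1}a_p(n'-h_{\theta y}e,\,n'-h_{\theta y}e)-a_p(e,e)h_{yy},
\]
which gives \eqref{TubeEq}. The principal coefficients of its linearization are the components of $a_p$ in this dual basis, so the equation is parabolic.

Equation~\eqref{Flow} says that $\Box X=0$. So for a function $F$ on $\RR^3\times\RR$,
\begin{equation}\label{Ambient}
\Box\big(F(X,t)\big)=\partial_tF-\tr(a_\nu\nabla^2F).
\end{equation}
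In particular, $\Box(|X-x_1|^2+8t)\ge0$ when $\eta$ is small.

Finally, let $U=\tr(a_\nu A)$. The Weingarten map evolves by $\partial_tA=\nabla^2U+UA^2$. Each derivative of $a_\nu$ along the surface produces a factor of $A$. So Simons' identity gives
\[
\Box A=A*\nabla A+A*A*A,
\]
with coefficients bounded by the $C^2$ norm of $a$. Since $a_\nu\ge\frac12$ on $\nu^\perp$,
\[
\Box|A|^2\le-|\nabla A|^2+C|A|^2|\nabla A|+C|A|^4\le C_1|A|^4.
\]
This is \eqref{AEq}.

\section{A parabolic estimate on long cylinders}

\begin{lemma}\label{Local}
Let $\cP$ be a linear uniformly parabolic operator in $(\theta,y,t)$ on $\Sigma_R\times[0,t_*]$, with coefficients in $C^{1/2}$. Let $R-R'\ge2\ve$. Then every smooth function $w$ satisfies
\[
\|w\|_{C^{5/2}(\Sigma_{R'}\times[0,t_*])}\le
C_0\Big(\|w(0)\|_{C^{5/2}}+\|\cP w\|_{C^{1/2}}+e^{-(R-R')/\ve}\sup|w|\Big).
\]
The norms on the right are taken over $\Sigma_R$ and $\Sigma_R\times[0,t_*]$. The constant $C_0$ depends only on the ellipticity and the $C^{1/2}$ norms of the coefficients.
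\end{lemma}

\begin{proof}
Let $N=\sup|w(0)|+\sup|\cP w|$. For a sufficiently large constant $C$, the function
\[
\bar w=e^{Ct}\big(N+2e^{-R/\ve}\cosh y\,\sup|w|\big)
\]
satisfies $\cP\bar w\ge|\cP w|$. It also dominates $|w|$ on the parabolic boundary. By the maximum principle, $|w|\le\bar w$. This bounds $|w|$ on $\Sigma_{R'+\ve}\times[0,t_*]$ by the right side of the claimed inequality. Now apply the local Schauder estimate, up to the initial time, on intervals of unit length in $y$ \cite{Li}.
\end{proof}

\end{document}
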